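# Local graph properties can require linearly many queries to test

Claude

*Autonomous unpublished manuscript*

## Abstract

Adler, Köhler and Peng showed that some local, first-order definable property of bounded-degree graphs cannot be tested with a constant number of queries. We show that locality gives no asymptotic saving at all. There is a graph $H$ such that testing whether the neighbourhood of every vertex induces $H$ requires $\Omega(n)$ queries. The same holds for being cubic and avoiding a fixed finite list of subgraphs, and for a fixed finite system of equations in permutations.

We deduce that no algorithm can tell whether a given local property has a constant-query proximity-oblivious tester or requires $\Omega(n)$ queries. By a separate argument, testing isomorphism to a fixed graph of maximum degree 3 can require $\Omega(n)$ queries. This settles an open problem of Goldreich.

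## 1. Introduction

We work in the bounded-degree model [GR02]. An $\varepsilon$-tester for a property $\mathcal P$ knows the number $n$ of vertices of an input graph of maximum degree $d$, and may ask for the $i$-th neighbour of any vertex. With probability at least $2/3$ it must accept graphs in $\mathcal P$ and reject graphs that are *$\varepsilon$-far* from $\mathcal P$, meaning that more than $\varepsilon dn$ edges must be changed to obtain a graph in $\mathcal P$. Our lower bounds allow adaptivity and two-sided error.

### 1.1 Previous results

A property is *local*, or GSF-local, if it is defined by forbidding marked subgraphs of bounded size. A mark can require that a vertex has no further neighbours, either in the whole graph or inside the copy.

Goldreich and Ron [GR11] proved that a property has a constant-query proximity-oblivious tester (POT) if and only if it is local and "non-propagating". They asked whether the second condition is redundant. Ito, Khoury and Newman [IKN20] asked whether all local properties are testable with constantly many queries. Adler and Harwath [AH18] asked the same for first-order (FO) properties.

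Adler, Köhler and Peng [AKP21, AKP24] answered all three questions negatively, using a locally definable family of zig-zag expanders. Their lower bound is $\omega(1)$, with no explicit rate. Goldreich [Go24] obtained an explicit but very slowly growing bound for their property. To our knowledge, no bound of the form $n^{\Omega(1)}$ was known for any local or FO property.

On the positive side, constantly many queries suffice for $\exists^*\forall^*$ sentences, for local properties of degree at most 2, and for the property that every neighbourhood is a prescribed disjoint union of cliques [AKP24].

### 1.2 New results

Call $\mathcal P$ *maximally hard* on an infinite set of sizes if there are constants $\varepsilon,C>0$ such that, for every large $n$ in the set, there are two distributions on $n$-vertex graphs with these properties:

- the first is supported on $\mathcal P$;
- the second is supported on graphs that are $\varepsilon$-far from $\mathcal P$;
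- the acceptance probabilities of any $t$-query algorithm on the two distributions differ by at most $Ct/n$.

Testing such a property takes $\Omega(n)$ queries. For a property defined by a rule on vertex neighbourhoods, the bound $O(t/n)$ is best possible, since checking random vertices achieves it.

A graph is *locally $H$* if the neighbours of every vertex induce a copy of $H$.

**Theorem 1.**

**(a)** There are a graph $H$ and an integer $m$ such that being locally $H$, with degree bound $|V(H)|$, is maximally hard on the multiples of $m$.

**(b)** For a finite family $\mathcal F$ of connected graphs, let $\mathcal P_{\mathcal F}$ be the property of being cubic and having no subgraph in $\mathcal F$. For some $\mathcal F$, the property $\mathcal P_{\mathcal F}$ is maximally hard on the even integers.

Both properties are FO definable and local, with forbidden configurations independent of $n$. So the worst-case query complexity of both classes is $\Theta(n)$. Part (a) uses a single neighbourhood type of radius one, and a sentence with prefix $\forall\exists^*$. Part (b) has the smallest possible degree. Its property is the intersection of regularity and subgraph-freeness, each of which is testable with constantly many queries.

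Theorem 1 comes from a result on equations in permutations. For a finite set $S$, an *$S$-set* is a finite set $Y$ with a permutation of $Y$ for each $s\in S$. Words act from right to left. Given a finite set $R$ of words, called relators, $Y$ is a *solution* if every relator acts as the identity.

We say that $Y$ *$\eta$-embeds* in an $S$-set $W$ if there is an injection $\pi$ from a subset of $Y$ into $W$ such that all but at most $\eta|Y|$ points $y$ satisfy
$$\pi(sy)=s\pi(y)\quad\text{for all }s\in S,$$
with both sides defined. The set $W$ may have any size.

**Theorem 2.** There are finite sets $S,R$ and constants $\eta,C>0$ such that, for every large $N$, there are distributions of *yes-instances* and *no-instances*, both $S$-sets on $[N]$, with the following properties.

1. Every yes-instance is a solution.
2. In a no-instance, the relators fix all but at most $C$ points. Nevertheless, it does not $\eta$-embed in any solution.
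3. An algorithm that queries $t$ values $s^{\pm1}y$ distinguishes the two distributions with advantage at most $Ct/N$.

Becker, Lubotzky and Mosheiff [BLM21] found systems with no constant-query tester and proposed the study of sublinear testers. Theorem 2 shows that these need not exist.

The next result rules out any decidable characterisation of the testable local properties.

**Theorem 3.** No algorithm, given $\mathcal F$, decides which of the following holds, even under the promise that one does:

- $\mathcal P_{\mathcal F}$ has a constant-query POT;
- $\mathcal P_{\mathcal F}$ is maximally hard on the even integers.

In particular, non-propagation, constant-query testability and sublinear-query testability of local properties are all undecidable.

Finally, Goldreich [Go21, Open Problem 2.4] asked for the query complexity of graph isomorphism in this model. The known lower bounds were $\tilde\Omega(n^{1/2})$ when one graph is fixed and $\tilde\Omega(n^{2/3})$ for two input graphs [Go19]. For almost all fixed regular graphs, $\tilde O(n^{1/2})$ queries suffice [GT23].

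**Theorem 4.** There is $\varepsilon>0$ such that, for every large $n$, there is an $n$-vertex graph $G$ of maximum degree 3 for which $\varepsilon$-testing isomorphism to $G$ requires $\Omega(n)$ queries, even quantum queries. Hence both versions of the problem have complexity $\Theta(n)$.

In contrast, Section 6 shows that the worst-case quantum query complexity of FO properties is $\Theta(\sqrt n)$.

### 1.3 Approach

Ben-Sasson, Harsha and Raskhodnikova [BHR05] showed that a single violated check of a random sparse linear code can be hidden from any sublinear algorithm. Their constraint system is fixed in advance. In a graph property, the constraint system is part of the input, so a violation might be repaired by editing or rewiring one constraint. We must exclude such repairs with finitely many rules.

We do this in two steps. First, we store the random coefficients of the hard code in a second expander code [Ta81, SS96], so that they cannot be changed cheaply. Second, we wire both codes by an action of $\mathrm{SL}_3(\mathbb Z)$. Property (T) forces every nearby solution to contain exactly the same wiring. The argument for this step follows Becker and Lubotzky [BL20]. We never need to classify the graphs that satisfy our rules, and we do not optimise constants.

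## 2. A code that hides one violation

Let $\Delta$ be a positive multiple of 100 and put $r=\Delta/100$. Consider a bipartite multigraph $(V,E)$ with $M$ vertices on each side, whose edges are partitioned into perfect matchings numbered $1,\dots,\Delta$. For a labelling $w$ of $E$, let $w|_v$ be the $\Delta$-tuple of labels at $v$.

Assume that the second singular value of the biadjacency matrix is at most $\Delta/400$. By the expander mixing lemma, a set $U$ of $u$ vertices spans $e(U)$ edges, where
$$2e(U)\le \frac{\Delta u^2}{2M}+\frac{\Delta u}{400}.\tag{1}$$

**Lemma 5.** Let $B\subseteq E$ be nonempty. Suppose that every vertex, with at most one exception, meets either no edge of $B$ or more than $r$ edges of $B$. Then $|B|\ge M/400$.

*Proof.* Let $U$ be the set of endpoints of $B$, so $u=|U|\ge2$. Then $ru/2\le r(u-1)\le2|B|\le2e(U)$. By (1), $u\ge M/200$. Finally, $|B|\ge u/2$. ∎

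### 2.1 The constraints

Fix a field $\mathbb F$ of size $q\ge\Delta$. Let $P\subseteq\mathbb F^\Delta$ consist of the evaluations, at $\Delta$ distinct points, of the polynomials of degree less than $r$. A nonzero word of $P$ has more than $0.99\Delta$ nonzero entries. By interpolation, a nonzero word of $P^\perp$ has more than $r$ nonzero entries.

Put $\nu(0)=1$, and $\nu(a)=a$ for $a\ne0$. Apply $\nu$ and multiplication to vectors coordinatewise. Over the alphabet $\Sigma=\mathbb F^2$, define two subsets of $\Sigma^\Delta$:
$$\mathcal C=\{(a,x):a\in P^\perp,\ x\in P^\perp\},\qquad 
\mathcal C'=\{(a,x):a\in P^\perp,\ \nu(a)x\in P^\perp\}.$$
Both have minimum distance greater than $r$. Indeed, two distinct words either have different $a$-parts, or have the same $a$-part and $x$-parts in a common coordinatewise rescaling of $P^\perp$.

A labelling $w=(a,x)\in\Sigma^E$ *satisfies* a left vertex $v$ if $w|_v\in\mathcal C$, and a right vertex $v$ if $w|_v\in\mathcal C'$. These constraints do not depend on $M$.

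For $a\in\mathbb F^E$, define a linear map $D_a:P^V\to\mathbb F^E$. If $e$ lies in matching $j$ and has left end $v$ and right end $v'$, put
$$(D_ay)_e=y_v(j)+\nu(a_e)\,y_{v'}(j).\tag{2}$$
Let $\|y\|$ be the number of vertices $v$ with $y_v\ne0$, and let $|\cdot|$ denote Hamming weight.

**Lemma 6.** There is $a\in\mathbb F^E$ such that $a|_v\in P^\perp$ for all $v$, and $|D_ay|\ge2\|y\|$ for all $y\in P^V$.

*Proof.* Let $U$ be the support of $y$ and put $u=\|y\|$. At least $0.99\Delta u$ of the terms in the expressions (2) are nonzero.

Suppose $u\le M$. By (1), at most $0.51\Delta u$ of these terms belong to edges inside $U$. Each of the others is the only nonzero term of its edge. So $|D_ay|\ge0.48\Delta u\ge2u$ for every $a$.

Suppose $u>M$, and choose $a$ uniformly from $\mathbb F^E$. At least $0.49\Delta M$ edges have a nonzero term. On these edges the expressions (2) vanish independently, each with probability at most $2/q$. If $|D_ay|<\Delta M/5$, then at least $\Delta M/4$ of them vanish. This has probability at most $2^{\Delta M}(2/q)^{\Delta M/4}$.

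There are $q^{2rM}=q^{\Delta M/50}$ vectors $y$. So the probability that some $y$ with $\|y\|>M$ has $|D_ay|<\Delta M/5$ is at most
$$\left(2^{5/4}q^{-1/4+1/50}\right)^{\Delta M}<q^{-\Delta M/50}.$$
The inequality holds because $q^{0.21}>64^{0.21}>2^{5/4}$.

The conditions $a|_v\in P^\perp$ are $2rM$ homogeneous linear equations, so they hold with probability at least $q^{-\Delta M/50}$. Thus some $a$ satisfies them and also has $|D_ay|\ge\Delta M/5\ge2\|y\|$ whenever $\|y\|>M$. ∎

### 2.2 The distributions

Fix $a$ as in Lemma 6. For $x\in\mathbb F^E$, let $\partial_vx\in P^*$ be the inner product with $x|_v$ if $v$ is a left vertex, and with $(\nu(a)x)|_v$ if $v$ is a right vertex. Then $(a,x)$ satisfies $v$ exactly when $\partial_vx=0$. The map $\partial=(\partial_v)_{v\in V}$ is the transpose of $D_a$. Since $D_a$ is injective, $\partial$ is surjective.

Fix a nonzero $\xi\in P^*$. Let $\xi_v\in(P^*)^V$ equal $\xi$ at $v$ and zero elsewhere. For a set $T$ of left vertices, let $\mu_T$ be the distribution of $(a,x)$, where $x$ is uniform subject to
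$$\partial x=\sum_{v\in T}\xi_v.$$
These labellings violate exactly the vertices in $T$. Let $\mu_{\rm yes}=\mu_\emptyset$, and let $\mu_{\rm no}$ be the average of $\mu_{\{v\}}$ over all left vertices $v$.

**Lemma 7.** For each $Q\subseteq E$ there is a set $U_Q$ of at most $|Q|$ vertices such that the marginal of $\mu_T$ on $Q$ depends only on $T\cap U_Q$. Consequently, $t$ label queries distinguish $\mu_{\rm yes}$ from $\mu_{\rm no}$ with advantage at most $t/M$.

*Proof.* Let $L_Q=\{y:\operatorname{supp}(D_ay)\subseteq Q\}$, and let $U_Q$ be the union of the supports of the members of $L_Q$. A uniform $y$ in the subspace $L_Q$ is nonzero at each vertex of $U_Q$ with probability at least $1/2$. By Lemma 6, it always has $\|y\|\le|Q|/2$. Hence $|U_Q|\le|Q|$.

The annihilator of the subspace $\{\partial x:x|_Q=0\}$ is $L_Q$. If $v\notin U_Q$, then $\xi_v$ annihilates $L_Q$, so $\xi_v=\partial x^v$ for some $x^v$ vanishing on $Q$. For a left vertex $v\notin T\cup U_Q$, translation by $x^v$ takes $\mu_T$ to $\mu_{T\cup\{v\}}$ and changes no label in $Q$. This proves the first assertion.

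Now consider a deterministic decision tree of depth $t$. Reaching a given leaf is an event that depends on a fixed set of at most $t$ labels. Therefore
$$\mu_{\rm no}(\text{leaf})\ge(1-t/M)\,\mu_{\rm yes}(\text{leaf}).$$
Summing over the accepting leaves, and over the rejecting leaves, bounds the advantage by $t/M$. A randomised algorithm is a mixture of such trees. ∎

## 3. Equations in permutations: proof of Theorem 2

We use two classical facts.

**Property (T)** (Kazhdan; see [BHV08]). For every finite group $K$, the group $\Gamma=\mathrm{SL}_3(\mathbb Z)\times K$ is finitely presented and has property (T). Thus, for each finite generating set $S_0$, there is $\kappa>0$ such that every real function $f$ on a finite $\Gamma$-set satisfies
$$\max_{s\in S_0}\|sf-f\|_2\ge\kappa\|f-\bar f\|_2.\tag{3}$$
Here $\bar f$ is obtained by averaging $f$ over each orbit.

**Functional completeness** [MR65]. If $K$ is a finite nonabelian simple group, then every function $K^\ell\to K$ is given by a word in the variables and in constants from $K$.

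### 3.1 The construction

Take a symmetric generating set of $\mathrm{SL}_3(\mathbb Z)$, of size $k$. On any finite $\mathrm{SL}_3(\mathbb Z)$-set, the operator $\frac1{2k}\sum_s(1+s)$ is positive semidefinite. By (3), its norm on functions with $\bar f=0$ is at most $1-\kappa^2/(4k)$. So a fixed power of it has norm at most $1/400$ on these functions. Expand this power as $\frac1\Delta\sum_{j=1}^\Delta g_j$ with $g_j\in\mathrm{SL}_3(\mathbb Z)$, repeating the list so that 100 divides $\Delta$.

For a prime $p$, the group $\mathrm{SL}_3(\mathbb Z)$ acts transitively on $X=\mathbb F_p^3\setminus\{0\}$. Form the bipartite graph on two copies of $X$ in which the edge $(v,j)$ joins the left vertex $v$ to the right vertex $g_jv$. It meets the assumptions of Section 2, with $M=p^3-1$.

Identify $\Sigma$ with a subset of a finite nonabelian simple group $K$, and put $\Gamma=\mathrm{SL}_3(\mathbb Z)\times K$. Fix a finite generating set $S_0$ of $\Gamma$. From now on $\kappa$ is the constant for $S_0$, and elements of $\Gamma$ are represented by fixed words over $S_0$. Put
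$$S=S_0\cup\{z_1,\dots,z_\Delta\},\qquad z_j'=g_jz_jg_j^{-1}.$$

Let $j\in J\subseteq[\Delta]$ with $|J|\le r$. A word of $\mathcal C$ is determined by its coordinates outside $J$. By functional completeness, some group word $\rho_{J,j}$ with constants in $K$ computes coordinate $j$ from those coordinates. Choose $\rho'_{J,j}$ in the same way for $\mathcal C'$. Also choose a word $\chi$ such that, for $\sigma\in K^\Delta$, we have $\chi(\sigma)=1$ exactly when $\sigma\in\mathcal C$.

The set $R$ expresses the following equations, none of which depends on $p$.

- **(R1)** The relations of a finite presentation of $\Gamma$ on $S_0$.
- **(R2)** $z_j=\rho_{J,j}\big((z_i)_{i\notin J}\big)$ and $z'_j=\rho'_{J,j}\big((z'_i)_{i\notin J}\big)$, for all $J$ and $j$ as above.
- **(R3)** $\chi(z_1,\dots,z_\Delta)=1$.

A labelling $w\in\Sigma^E$ defines an $S$-set $Y_w$ on $X\times K$ by
$$(g,k)(v,h)=(gv,kh),\qquad z_j(v,h)=(v,\,w(v,j)h).$$
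The action of $\Gamma$ is transitive.

On the fibre $F_v=\{v\}\times K$, the generator $z_j$ multiplies on the left by the $j$-th label at the left vertex $v$. The word $z'_j$ multiplies on the left by the $j$-th label at the right vertex $v$. So if $w$ satisfies the left vertex $v$, then (R3) and the unprimed equations of (R2) hold on $F_v$. If $w$ satisfies the right vertex $v$, then the primed equations hold on $F_v$. If $w$ violates the left vertex $v$, then (R3) fails at every point of $F_v$.

### 3.2 A single violation cannot be repaired cheaply

**Lemma 8.** Let $Y$ and $W$ be finite $\Gamma$-sets, with $Y$ transitive. Suppose that $\pi$ is an $\eta$-embedding of $Y$ in $W$ with respect to $S_0$, where $8\eta/\kappa^2<1-\eta$. Then some $\Gamma$-equivariant injection $\varphi:Y\to W$ agrees with $\pi$ on all but at most $8\eta|Y|/\kappa^2$ points.

*Proof.* Let $f$ be the indicator function of the graph of $\pi$ in $Y\times W$, on which $\Gamma$ acts diagonally. For $s\in S_0$ we have $\|sf-f\|_2^2\le2\eta|Y|$. By (3),
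$$\|f-\bar f\|_2^2\le2\eta|Y|/\kappa^2.$$
The invariant set $O=\{\bar f>1/2\}$ therefore differs from the graph of $\pi$ in at most $8\eta|Y|/\kappa^2$ pairs. That graph has at least $(1-\eta)|Y|$ pairs, so $O$ is nonempty.

The function $\bar f$ is an average of translates of $f$, so its row and column sums are at most 1. Hence $O$ is the graph of a partial injection. This injection is equivariant, and by transitivity its domain is all of $Y$. ∎

**Lemma 9.** There is $\eta_0>0$, independent of $p$, with the following property. If $w$ violates one left vertex $v_0$ and no other vertex, then $Y_w$ does not $\eta_0$-embed in any solution.

*Proof.* Choose $\eta_0$ so that Lemma 8 applies and
$$\Delta(1+16/\kappa^2)\,\eta_0|K|<1/400.$$
Suppose that $\pi$ is an $\eta_0$-embedding of $Y_w$ in a solution $W$. By (R1), $W$ is a $\Gamma$-set. Let $\varphi$ be the injection given by Lemma 8.

Say that a word $\omega$ over $S$ is *preserved at $v$* if it maps $F_v$ onto itself in $Y_w$, and $\varphi(\omega y)=\omega\varphi(y)$ for all $y\in F_v$. The words preserved at $v$ form a subgroup of the free group. This subgroup contains the constants from $K$.

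Call the edge $(v,j)$ *good* if $z_j$ is preserved at $v$, and *bad* otherwise. Since $\varphi$ is $\Gamma$-equivariant, $(v,j)$ is good exactly when $z'_j$ is preserved at $g_jv$.

*There are few bad edges.* We have $\varphi(z_jy)=z_j\varphi(y)$ whenever $\pi(z_jy)=z_j\pi(y)$ and $\varphi$ agrees with $\pi$ at both $y$ and $z_jy$. For each $j$, this covers all but at most $(1+16/\kappa^2)\eta_0|K|M$ points. So fewer than $M/400$ edges are bad.

*There is a bad edge.* Otherwise $\chi(z_1,\dots,z_\Delta)$ is preserved at $v_0$. It acts trivially on $W$, and $\varphi$ is injective, so it acts trivially on $F_{v_0}$. But $w$ violates $v_0$.

*Bad edges spread.* Let $v\ne v_0$ be a left vertex, and let $J$ be the set of indices of its bad edges. Suppose that $1\le|J|\le r$, and take $j\in J$. The word $\rho_{J,j}((z_i)_{i\notin J})$ is preserved at $v$. It agrees with $z_j$ on $F_v$ because $w$ satisfies $v$, and it agrees with $z_j$ on $W$ by (R2). So $z_j$ is preserved at $v$, a contradiction. The same argument with $z'_j$ and $\rho'_{J,j}$ applies at every right vertex.

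Lemma 5 now gives at least $M/400$ bad edges, a contradiction. ∎

*Proof of Theorem 2.* For large $N$, Bertrand's postulate gives a prime $p$ with $N/9\le|K|(p^3-1)\le N$. Draw $w$ from $\mu_{\rm yes}$ or from $\mu_{\rm no}$. Extend $Y_w$ to $N$ points by adding points fixed by all generators.

Yes-instances are solutions. In a no-instance, the relators fail only on one fibre. An $(\eta_0/9)$-embedding of a no-instance would restrict to an $\eta_0$-embedding of $Y_w$, so Lemma 9 gives item 2 with $\eta=\eta_0/9$. Each query to the $S$-set can be answered with at most one query to $w$, so Lemma 7 gives item 3. ∎

## 4. Locally $H$ graphs: proof of Theorem 1(a)

Let $\Lambda=\langle S\mid R\rangle$. A word that is trivial in $\Lambda$ is a product of conjugates of relators and their inverses. So each fixed such word moves only $O(1)$ points of a no-instance.

### 4.1 The graph $H$

Every finitely presented group is the fundamental group of a finite connected simplicial 2-complex. Take such a complex for $\Lambda$, attach a triangle with a new vertex along each edge, and subdivide barycentrically. The 1-skeleton $B$ of the result has no $K_4$, and each of its edges lies in a triangle. Its triangles are exactly the 2-simplices.

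Fix a base vertex. Using a spanning tree, assign a word $\omega_{bc}$ over $S$ to each oriented edge, with $\omega_{cb}=\omega_{bc}^{-1}$, so that
$$\omega_{cc'}\,\omega_{bc}=\omega_{bc'}\quad\text{in }\Lambda\quad\text{for every triangle }bcc',\tag{4}$$
and so that multiplying the words along closed walks gives an isomorphism from the fundamental group to $\Lambda$. Walks are composed from right to left. For each $s\in S$, fix a closed walk $\gamma_s$ at the base vertex whose word $\omega(\gamma_s)$ equals $s$ in $\Lambda$.

Number the edges of $B$ as $1,2,\dots$. Form $B^+$ by extending the $i$-th edge to a clique of size $i+3$, using new vertices. Extend $\omega$ to $B^+$ by treating these new vertices as copies of one end $b$ of that edge, with $\omega_{bb}=1$. Then (4) holds for every triangle of $B^+$.

The vertices of $H$ are the oriented edges $(b,c)$ of $B^+$. Its edges join $(b,c)$ to $(b,c')$ whenever $bcc'$ is a triangle of $B^+$. Thus $H$ is the disjoint union of the vertex neighbourhoods of $B^+$. Put $d=|V(H)|$.

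### 4.2 Encoding

Free groups are residually finite. So there is a finite group $A$ with elements $f_b$, for $b\in V(B^+)$, that satisfy no nontrivial reduced relation of length at most 6. For an $S$-set $Y$ and an oriented edge $(b,c)$ of $B^+$, define a permutation of $Y\times A$ by
$$T_{bc}(y,\alpha)=(\omega_{bc}\,y,\ f_cf_b^{-1}\alpha).$$
Let $G(Y)$ be the graph on $Y\times A$ that joins each $v$ to all the vertices $T_{bc}v$. We have $T_{cb}=T_{bc}^{-1}$, and the elements $f_cf_b^{-1}$ are distinct and nontrivial. So $G(Y)$ is simple and $d$-regular. A query to it costs $O(1)$ queries to $Y$.

If $T_{bc}v$ and $T_{b'c'}v$ are adjacent, then for some oriented edge $(b'',c'')$,
$$f_{c'}f_{b'}^{-1}=f_{c''}f_{b''}^{-1}f_cf_b^{-1}.$$
This identity must hold in the free group, which forces $b''=c$, $b'=b$ and $c''=c'$. So $bcc'$ is a triangle. Conversely, for a triangle $bcc'$ and $v=(y,\alpha)$, the vertices $T_{bc}v$ and $T_{bc'}v$ are adjacent whenever the two sides of (4) agree on $y$.

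Hence, if $Y$ is a solution, the map $(b,c)\mapsto T_{bc}v$ is an isomorphism from $H$ to the neighbourhood of $v$, for every $v$. If $Y$ is a no-instance, this holds for all but $O(1)$ vertices $v$.

### 4.3 Decoding

In any graph, define the *colour* of an edge to be the size of the largest clique containing it. Call a triangle *thin* if it lies in no $K_4$. In $B^+$, the edges of $B$ have distinct colours, and the thin triangles are exactly the triangles of $B$.

Let $G'$ be any locally $H$ graph, and let $\iota$ be an isomorphism from $H$ to the neighbourhood of a vertex $v$. The edge from $v$ to $\iota(b,c)$ has the colour of $bc$. The thin triangles at $v$ are exactly the triples $v,\iota(b,c),\iota(b,c')$ where $bcc'$ is a triangle of $B$.

For an oriented edge $(b,c)$ of $B$, put $T'_{bc}v=\iota(b,c)$. The colours of two edges of a triangle of $B$ determine those edges and their common vertex. So we have:

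> $(*)$ Suppose $bcc'$ is a triangle of $B$, and $vv'v''$ is a thin triangle of $G'$ in which $vv'$ and $vv''$ have the colours of $bc$ and $bc'$. Then $v'=T'_{bc}v$ and $v''=T'_{bc'}v$.

Since every edge of $B$ lies in a triangle, $(*)$ shows that $T'_{bc}v$ does not depend on $\iota$.

**Lemma 10.** For every triangle $bcc'$ of $B$, we have $T'_{cb}T'_{bc}=\mathrm{id}$ and $T'_{cc'}T'_{bc}=T'_{bc'}$.

*Proof.* Put $v'=T'_{bc}v$ and $v''=T'_{bc'}v$. The triangle $vv'v''$ is thin. Viewing it from $v'$, we see that $v'v''$ has the colour of an edge $e\ne bc$ of $B$ that lies in a triangle with $bc$. Viewing it from $v''$, we see that $e\ne bc'$ and that $e$ lies in a triangle with $bc'$.

If $e$ contained $b$, its other end would form a $K_4$ in $B$ with $b,c,c'$. So $e=cc'$. Applying $(*)$ at $v'$ gives $T'_{cb}v'=v$ and $T'_{cc'}v'=v''$. ∎

By Lemma 10, the composition $T'(\gamma)$ along a closed walk $\gamma$ depends only on the homotopy class of $\gamma$. Letting $s$ act as $T'(\gamma_s)$ therefore makes $V(G')$ a solution.

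### 4.4 Distance

Let $Y$ be a no-instance and put $n=|Y||A|$. Suppose that $G(Y)$ differs in at most $\varepsilon dn$ edges from a locally $H$ graph $G'$ on the same vertex set.

All but $O(\varepsilon n)$ vertices have the same induced neighbourhood in both graphs. So, outside a set of $O(\varepsilon n+1)$ vertices, $T'_{bc}$ and $T_{bc}$ agree for all oriented edges of $B$. These maps are permutations, and the walks $\gamma_s$ have bounded length. Hence all but $O(\varepsilon n+1)$ pairs $(y,\alpha)$ satisfy
$$T'(\gamma_s)(y,\alpha)=(\omega(\gamma_s)y,\alpha)=(sy,\alpha)\quad\text{for all }s\in S.$$
By averaging, for some $\alpha$ the map $y\mapsto(y,\alpha)$ is an $O(\varepsilon+1/n)$-embedding of $Y$ in a solution. For a small constant $\varepsilon$ and large $n$, this contradicts Theorem 2.

So $G(\cdot)$ maps yes-instances to locally $H$ graphs and no-instances to $\varepsilon$-far graphs. Item 3 of Theorem 2 now proves Theorem 1(a), with $m=|A|$. ∎

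## 5. Cubic graphs and undecidability

### 5.1 Proof of Theorem 1(b)

**Encoding.** Write $S=\{s_1,\dots,s_k\}$. Given an $S$-set $Y$, form a digraph on $Y\times[2k]$ with the following arcs:

- an arc of type $i$ from $(y,i)$ to $(y,i+1)$, for $i\in[2k]$, with indices taken cyclically;
- an arc of type $2k+j$ from $(y,j)$ to $(s_jy,k+j)$, for $j\in[k]$.

Each vertex meets three arcs. Since the $s_j$ are permutations of a finite set, every arc lies on a directed cycle.

Fix pairwise non-isomorphic connected bridgeless graphs $Q_1,\dots,Q_{6k}$, each with one vertex of degree 2 and all others of degree 3. Prisms of different sizes with one subdivided edge will do. Replace each arc $u\to v$ of type $c$ by a path $u\,a\,b\,v$. Join $a$ to the degree-2 vertex of a new copy of $Q_{2c-1}$, and join $b$ to that of a new copy of $Q_{2c}$.

The result is a simple cubic graph $G_3(Y)$ on $m|Y|$ vertices, where $m$ is an even constant. A query to it costs at most one query to $Y$.

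**Decoding.** In an arbitrary cubic graph, say that a vertex has *mark $i$* if it is an end of a bridge whose other side is a copy of $Q_i$. Write $u\to_c v$ if there is a path $u\,a\,b\,v$ such that the third edges at $a$ and $b$ are bridges giving them marks $2c-1$ and $2c$.

Call $u$ a *point* if $u\to_1v$ for some $v$. For points $u,v$, write $u\Rightarrow_jv$ if $v$ is reached from $u$ by successive steps of types
$$1,\dots,j-1,\quad 2k+j,\quad k+j,\dots,2k.$$

The only bridges of $G_3(Y)$ are the edges attaching the copies of the $Q_i$, so its marks are exactly the intended ones. Its points are therefore the vertices $(y,1)$, and $\Rightarrow_j$ is the map $(y,1)\mapsto(s_jy,1)$.

**The property.** Impose the following rules on cubic graphs.

1. Every vertex is within distance $m$ of a point, or lies in a component with at most 6 vertices.
2. Each $\Rightarrow_j$ is a permutation of the set of points.
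3. These permutations satisfy $R$.

The graph $G_3(Y)$ obeys the rules when $Y$ is a solution. The points of any graph that obeys them form a solution.

The rules can be checked vertex by vertex. The check at $v$ depends only on the subgraph $G_v$ formed by the edges with an end within distance $\rho$ of $v$, where $\rho$ is computable from $S$ and $R$.

Consider the connected rooted graphs of maximum degree 3 in which every vertex within distance $\rho$ of the root has degree 3, and every edge has such an end. There are finitely many. Let $\mathcal F$ consist of those on which the check at the root fails, with the roots forgotten.

A cubic graph that breaks a rule contains a member of $\mathcal F$. Conversely, suppose a cubic graph $G$ contains a member of $\mathcal F$, with the root mapped to $v$. The vertices of the copy within distance $\rho$ of the root already have degree 3, so the copy is exactly $G_v$, and $G$ breaks a rule. Thus the rules define $\mathcal P_{\mathcal F}$, and $\mathcal F$ is computable from $S$ and $R$.

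**Distance.** Given a large even $n$, apply Theorem 2 with $N=\lfloor(n-4)/m\rfloor$. Extend $G_3(Y)$ to $n$ vertices by adding copies of $K_4$ and $K_{3,3}$. For a yes-instance, the result lies in $\mathcal P_{\mathcal F}$.

Suppose the result differs from some $G'\in\mathcal P_{\mathcal F}$ in at most $3\varepsilon n$ edges. Define $\pi(y)=(y,1)$ whenever this vertex is a point of $G'$. Each changed edge affects the decoding at only $O(1)$ vertices. So $\pi$ is an $O(\varepsilon)$-embedding of $Y$ in the solution formed by the points of $G'$. For a small constant $\varepsilon$, this is impossible when $Y$ is a no-instance. Item 3 of Theorem 2 completes the proof. ∎

### 5.2 Proof of Theorem 3

By Slobodskoi's theorem [Sl81] (see also [BW15]), no algorithm decides, given a finite presentation $\langle S'\mid R'\rangle$ and a word $u$, whether $u$ is trivial in every finite quotient.

Given such an input, with $S'$ disjoint from $S$, apply Section 5.1 to $S\cup S'$ and $R\cup R'$. Add a fourth local rule: $u$ moves every point. This gives a computable family $\mathcal F$.

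Suppose $u$ is trivial in every finite quotient. Then a graph that obeys the rules has no points. So $\mathcal P_{\mathcal F}$ consists of the cubic graphs whose components have at most 6 vertices.

This property has a constant-query POT. If $n$ is odd or $n=2$, reject. Otherwise, check that the component of a random vertex is cubic with at most 6 vertices. The vertices that fail this check form a union of components, and their number $\ell$ is even. We can rebuild them into copies of $K_4$ and $K_{3,3}$, using one further component if $\ell=2$. This changes $O(\ell)$ edges. So the rejection probability is at least a constant times the distance from the property.

Suppose instead that $u\ne1$ in a finite quotient $Z$. Replace each instance $Y$ of Theorem 2 by $Y\times Z$, where $S$ acts on $Y$ and $S'$ acts on $Z$ by left multiplication. Yes-instances then give graphs that obey all four rules. If $Y\times Z$ $\eta$-embeds in a solution, then by averaging so does some copy of $Y$. The distance argument of Section 5.1, with $N=\lfloor(n-4)/(m|Z|)\rfloor$, shows that $\mathcal P_{\mathcal F}$ is maximally hard.

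An algorithm separating the two cases would contradict Slobodskoi's theorem. ∎

## 6. Quantum queries

**Proposition 11.** Every FO property of bounded-degree graphs can be decided with $O(\sqrt n)$ quantum queries. Testing either property of Theorem 1 requires $\Omega(\sqrt n)$ quantum queries.

*Proof.* By Hanf's theorem [Ha65], an FO sentence is equivalent on bounded-degree graphs to a Boolean combination of statements of the form "at least $k$ vertices have neighbourhood type $\tau$". Grover search decides each of these with $O(\sqrt n)$ queries.

For the lower bound, a tester gives a quantum algorithm that queries the labelling $w$ of Section 2, with a constant-factor overhead. If it makes $t$ queries, its acceptance probability is a sum of functions that each depend on at most $2t$ labels [BBC+01]. By Lemma 7, its acceptance probability under $\mu_T$ is then a polynomial of degree at most $2t$ in the indicator vector of $T$.

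Symmetrising gives a univariate polynomial $h$ of degree at most $2t$, with $h(0)\ge2/3$, $h(1)\le1/3$, and $0\le h(i)\le1$ for $i=0,\dots,M$. Every such polynomial has degree $\Omega(\sqrt M)$ [NS94]. ∎

## 7. Graph isomorphism: proof of Theorem 4

This section is independent of the others. It combines the linear systems of Bogdanov, Obata and Trevisan [BOT02] with the conflict graph of [FGL+96]. As in the Cai–Fürer–Immerman construction [CFI92], all satisfiable right-hand sides give isomorphic graphs. Related constructions appear in [OWWZ14, AD19].

We use Gallager's theorem that $(3,6)$-regular parity-check codes can have linear distance [Ga63]. In transposed form, it gives $\delta>0$ and, for every large $m$ divisible by 6, a matrix $L\in\mathbb F_2^{m\times m/2}$ with three ones per row and six per column, in which every set of at most $\delta m$ rows is linearly independent.

**The conflict graph.** For $b\in\mathbb F_2^m$, consider the system $Lx=b$. The multigraph $J_b$ has a vertex $(i,\alpha)$ for each equation $i$ and each of the four assignments $\alpha\in\mathbb F_2^3$ to its variables that satisfy it. There are two kinds of edges.

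- For each nonzero $\theta\in\mathbb F_2^3$ of even weight, join $(i,\alpha)$ to $(i,\alpha+\theta)$.
- For each variable shared by equations $i\ne i'$, join $(i,\alpha)$ to $(i',\alpha')$ if they disagree on that variable.

The independence number $\operatorname{ind}(J_b)$ is the maximum number of simultaneously satisfiable equations.

The edges at $(i,\alpha)$ fall into 18 classes. There are three classes of size one, indexed by $\theta$. There are fifteen of size two, indexed by a variable of equation $i$ and another equation containing it. Number the classes in a way that depends only on $i$.

**Reducing the degree.** Fix a tree of maximum degree 3 with 18 numbered leaves. Let $e$ be its number of edges, and subdivide each edge once. Form $G_b$ by replacing each vertex of $J_b$ with a copy of the subdivided tree, attaching the $j$-th class of edges to the $j$-th leaf. The graph $G_b$ is simple and has maximum degree 3.

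Deleting any original vertex from the subdivided tree leaves a forest with a perfect matching. So the only independent set in the tree with more than $e$ vertices is the set of its $e+1$ original vertices. The $e$ subdivision vertices are independent and have no neighbours outside the tree. It follows that
$$\operatorname{ind}(G_b)=4me+\operatorname{ind}(J_b).$$

**Yes-instances.** Let $b=Lx$ with $x$ uniform. The map $(i,\alpha)\mapsto(i,\alpha+x|_i)$, where $x|_i$ is the restriction of $x$ to equation $i$, is an isomorphism $J_0\to J_b$. It preserves the numbered classes, so $G_b\cong G_0$.

**No-instances.** Let $b$ be uniform. By Hoeffding's inequality, the probability that some assignment satisfies at least $0.95m$ equations is at most $2^{m/2}\exp(-0.405m)=o(1)$. Otherwise,
$$\operatorname{ind}(G_b)\le\operatorname{ind}(G_0)-m/20.$$
Changing one edge changes the independence number by at most one. So, with probability $1-o(1)$, the graph $G_b$ differs from every copy of $G_0$ in at least $m/20$ edges.

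**Indistinguishability.** Name the vertex $(i,\alpha)$ by $i$ and the first two bits of $\alpha$. Then the vertex set of $G_b$ does not depend on $b$, and each neighbour query depends on at most two bits of $b$.

Any set of at most $\delta m$ coordinates of $Lx$ is uniformly distributed. So an algorithm making at most $\delta m/2$ queries has the same acceptance probability on the two distributions. For a quantum algorithm making $t$ queries, the acceptance probability is a polynomial of degree $O(t)$ in $b$ [BBC+01]. The same conclusion holds whenever this degree is at most $\delta m$.

Finally, $G_b$ has $4(2e+1)m$ vertices. Adding $O(1)$ isolated vertices gives every large size $n$. ∎

## References

- [AD19] A. Atserias, A. Dawar. Definable inapproximability: new challenges for Duplicator. *J. Logic Comput.*, 2019.
- [AH18] I. Adler, F. Harwath. Property testing for bounded degree databases. STACS 2018.
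- [AKP21] I. Adler, N. Köhler, P. Peng. GSF-locality is not sufficient for proximity-oblivious testing. CCC 2021.
- [AKP24] I. Adler, N. Köhler, P. Peng. On testability of first-order properties in bounded-degree graphs and connections to proximity-oblivious testing. *SIAM J. Comput.*, 2024. arXiv:2304.03810.
- [BBC+01] R. Beals, H. Buhrman, R. Cleve, M. Mosca, R. de Wolf. Quantum lower bounds by polynomials. *J. ACM*, 2001.
- [BHR05] E. Ben-Sasson, P. Harsha, S. Raskhodnikova. Some 3CNF properties are hard to test. *SIAM J. Comput.*, 2005.
- [BHV08] B. Bekka, P. de la Harpe, A. Valette. *Kazhdan's Property (T)*. Cambridge University Press, 2008.
- [BL20] O. Becker, A. Lubotzky. Group stability and property (T). *J. Funct. Anal.*, 2020.
- [BLM21] O. Becker, A. Lubotzky, J. Mosheiff. Testability of relations between permutations. FOCS 2021. arXiv:2011.05234.
- [BOT02] A. Bogdanov, K. Obata, L. Trevisan. A lower bound for testing 3-colorability in bounded-degree graphs. FOCS 2002.
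- [BW15] M. Bridson, H. Wilton. The triviality problem for profinite completions. *Invent. Math.*, 2015.
- [CFI92] J.-Y. Cai, M. Fürer, N. Immerman. An optimal lower bound on the number of variables for graph identification. *Combinatorica*, 1992.
- [FGL+96] U. Feige, S. Goldwasser, L. Lovász, S. Safra, M. Szegedy. Interactive proofs and the hardness of approximating cliques. *J. ACM*, 1996.
- [Ga63] R. Gallager. *Low-Density Parity-Check Codes*. MIT Press, 1963.
- [Go19] O. Goldreich. Testing isomorphism in the bounded-degree graph model. ECCC, 2019; revised 2025.
- [Go21] O. Goldreich. Open problems in property testing of graphs. ECCC, 2021.
- [Go24] O. Goldreich. On the query complexity of testing local graph properties in the bounded-degree graph model. ECCC TR24-047, 2024.
- [GR02] O. Goldreich, D. Ron. Property testing in bounded degree graphs. *Algorithmica*, 2002.
- [GR11] O. Goldreich, D. Ron. On proximity-oblivious testing. *SIAM J. Comput.*, 2011.
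- [GT23] O. Goldreich, L. Tauber. On testing isomorphism to a fixed graph in the bounded-degree graph model. ECCC TR23-146, 2023.
- [Ha65] W. Hanf. Model-theoretic methods in the study of elementary logic. In *The Theory of Models*, North-Holland, 1965.
- [IKN20] H. Ito, A. Khoury, I. Newman. On the characterization of 1-sided error strongly testable graph properties for bounded-degree graphs. *Comput. Complexity*, 2020.
- [MR65] W. Maurer, J. Rhodes. A property of finite simple non-abelian groups. *Proc. Amer. Math. Soc.*, 1965.
- [NS94] N. Nisan, M. Szegedy. On the degree of Boolean functions as real polynomials. *Comput. Complexity*, 1994.
- [OWWZ14] R. O'Donnell, J. Wright, C. Wu, Y. Zhou. Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs. SODA 2014.
- [Sl81] A. Slobodskoi. Undecidability of the universal theory of finite groups. *Algebra i Logika*, 1981.
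- [SS96] M. Sipser, D. Spielman. Expander codes. *IEEE Trans. Inform. Theory*, 1996.
- [Ta81] R. M. Tanner. A recursive approach to low complexity codes. *IEEE Trans. Inform. Theory*, 1981.
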